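# Nonlinear stability of spiral waves and target patterns in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spectrally stable spiral waves and target patterns of planar reaction–diffusion systems are nonlinearly stable under all small bounded perturbations. The perturbed solution converges exponentially to a shifted pattern on a linearly expanding disc. On the whole plane it approaches a phase modulation of that pattern, described for all later times by a viscous eikonal equation. We then verify the spectral hypotheses for the one-armed spiral of the complex Ginzburg–Landau equation with small twist, which proves its nonlinear stability unconditionally.

## 1. Introduction

Spiral waves and target patterns are time-periodic solutions whose core emits waves into the surrounding medium. Jaramillo [J] studies their existence in a scalar model for the phase, the viscous eikonal equation with a slowly decaying inhomogeneity. We address the two questions behind that model. Do these patterns attract nearby solutions of the reaction–diffusion system itself? Does the eikonal equation describe those solutions for all time?

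### Previous results

* **Existence.** Kopell and Howard [KH] constructed spirals of the complex Ginzburg–Landau equation (CGL). Hagan [H] predicted formally that one-armed spirals of small twist are stable, and computed their wavenumber. Aguareles, Baldomá and M-Seara [ABS] proved the wavenumber formula. For general systems, see [S] for spirals and [KS] for target patterns.
* **Linear theory.** Sandstede and Scheel [SS] described the spectra of spirals, including the effect of exponential weights.
* **Nonlinear stability.** Beck, Nguyen, Sandstede and Zumbrun [BNSZ] proved that spectral stability implies nonlinear stability for sources in *one* space dimension, under localized perturbations. In the plane, stability theorems cover rotating patterns that tend to a stable constant [BL], the vortex of the real Ginzburg–Landau equation under radial perturbations [WX], and planar fronts [dRvW].

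To my knowledge, nonlinear stability has not been proved for any Archimedean spiral or target pattern of a reaction–diffusion system on $\mathbb R^2$, even assuming spectral stability. Nor has the spectral stability of the CGL spiral.

### The general theorem

Consider
$$u_t=D\Delta u+F(x,u),\qquad x\in\mathbb R^2,\quad u\in\mathbb R^d. \tag{1}$$
Here $D+D^{\mathsf T}>0$, and $F$ is smooth and bounded together with its derivatives for bounded $u$. Write $\hat x=x/|x|$. Let $U$ be a smooth solution, bounded with all its derivatives and periodic in $t$. We normalize the period to $1$.

**(H1) Far field.** There are a smooth $F_\infty(u)$, a number $k_0\ne0$ and a nonconstant $1$-periodic $u_\infty$ such that $u_\infty(t-k_0x_1)$ solves (1) with $F_\infty$ in place of $F$. There are also $\mu\in(\frac12,1]$ and a smooth $S:\{|x|\ge1\}\to\mathbb R/\mathbb Z$ such that, with $V=U-u_\infty(t-S)$ and for bounded $u$,
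$$|F-F_\infty|+|\partial_u(F-F_\infty)|+|\nabla S-k_0\hat x|+|\nabla^2S|+|V|+|V_t|+|V_{tt}|+|\nabla V_t|\le C|x|^{-\mu}.$$

The degree of $S$ is zero for a target pattern and counts the arms of a spiral. No rotational symmetry is assumed, and inhomogeneities with the slow decay considered in [J] are allowed.

**(H2) Stable plane wave.** On $L^2(\mathbb R/\mathbb Z)$ let
$$\mathcal L_\xi=D\big[(i\xi_1-k_0\partial)^2-\xi_2^2\big]-\partial+F_\infty'(u_\infty),\qquad |\xi_1|\le\pi|k_0|,\quad \xi_2\in\mathbb R.$$
These operators have spectrum in $\{\operatorname{Re}\lambda<0\}$, except for an algebraically simple eigenvalue $0$ at $\xi=0$. Its continuation satisfies
$$\lambda(\xi)=-ic_g\xi_1-d_\parallel\xi_1^2-d_\perp\xi_2^2+O(|\xi|^3),\qquad d_\parallel,d_\perp>0.$$

For $g=(x_*,t_*)$ put $U_g(x,t)=U(x+x_*,t+t_*)$. If $F$ depends on $x$, only $x_*=0$ is allowed.

**(H3) Stable core.** There is a positive $h\in L^2(\mathbb R^2)$, with $\log h$ Lipschitz, for which the following holds on $L^2_h=\{w:hw\in L^2\}$. The period map $\mathcal M$ of the linearization at $U$ has $1$ as an isolated eigenvalue, with spectral subspace spanned by the components of $\partial_gU_g(\cdot,0)|_{g=0}$. The rest of its spectrum lies in the open unit disc.

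The usual weight is $h=e^{-\eta|x|}$. These are the planar analogues of the hypotheses of [BNSZ]. Proposition 8 reduces (H3) to a condition on eigenvalues.

**Theorem 1.** *Assume (H1)–(H3). There are $\varepsilon_0,c,C,t_0>0$ such that the following holds whenever $\varepsilon=\|u(\cdot,0)-U(\cdot,0)\|_{L^\infty}\le\varepsilon_0$.*

*(a) The solution $u$ is global, and $\|u(t)-U(t)\|_{L^\infty}\le C\varepsilon$ for all $t\ge0$.*

*(b) There is $g$ with $|g|\le C\varepsilon$ such that $|u-U_g|\le C\varepsilon e^{-ct}$ for $|x|\le ct$.*

*(c) For $t\ge t_0$ there is a phase $\phi(x,t)$, with $|\phi|\le C\varepsilon$, such that on all of $\mathbb R^2$*
$$|\nabla\phi|+|u(x,t)-U_g(x,t+\phi(x,t))|\le C\varepsilon t^{-1/2}.$$

*(d) Let $s\ge t_0$, and let $\tilde\phi$ solve the viscous eikonal equation (8) below with $\tilde\phi(s)=\phi(s)$. Then $|u(x,t)-U_g(x,t+\tilde\phi)|\le C\varepsilon s^{1/2-\mu}$ for all $x$ and all $t\ge s$.*

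### The Ginzburg–Landau spiral

The CGL equation $B_t=(1+i\alpha)\Delta B+B-(1+i\beta)|B|^2B$ has *twist* $q=(\beta-\alpha)/(1+\alpha\beta)$. For small $q$ and $k$, a rescaling and a factor $e^{i\omega t}$ turn it into
$$A_t=(1+i\alpha)\big[\Delta A+(1+iq)(1-|A|^2)A-iqk^2A\big]. \tag{2}$$
By conjugation and reflection we may take $q>0$. The function $A_q=f(r)e^{i(\theta+\Theta(r))}$, with $\Theta(0)=0$ and $v=\Theta'$, is stationary when
$$f''+\frac{f'}r-\frac f{r^2}+f(1-f^2-v^2)=0,\qquad (rf^2v)'=-qrf^2(1-k^2-f^2). \tag{3}$$

We use the following theorem of [ABS]. *For small $q>0$ there is $k=k(q)$ such that (3) has a solution with $f(0)=v(0)=0$, with $f$ positive and increasing for $r>0$, and with $(f,f',v)\to(\sqrt{1-k^2},0,-k)$ as $r\to\infty$. For a constant $C_*>0$,*
$$\kappa:=qk=(C_*+o(1))\,e^{-\pi/(2q)}. \tag{4}$$

**Theorem 2.** *For every $\alpha\in\mathbb R$ there is $q_0>0$ such that the spiral $A_q$ is spectrally and nonlinearly stable for $0<q<q_0$. Precisely, $e^{2\pi it}A_q$ satisfies (H1)–(H3), with $\mu=1$, for the equation solved by $e^{2\pi it}A$.*

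*In particular, if $\varepsilon=\|A(0)-A_q\|_{L^\infty}\le\varepsilon_0(\alpha,q)$, then $\|A(t)-A_q\|_{L^\infty}\le C\varepsilon$ for all $t\ge0$, and there are $x_*,\vartheta_*=O(\varepsilon)$ with*
$$|A(x,t)-e^{i\vartheta_*}A_q(x+x_*)|\le C\varepsilon e^{-ct}\qquad\text{for }|x|\le ct.$$

For other spirals and for target patterns, (H2) and (H3) remain hypotheses to be checked in each model.

**Ideas and credit.** Pairing a weighted norm with an unweighted one goes back to Pego and Weinstein [PW]. The modulation ansatz is that of [DSSS]. The $L^\infty$ viewpoint comes from de Rijk [dR], and defining the phase by a forced Hamilton–Jacobi equation comes from [dRvW].

The last two papers remove the critical quadratic term by the Cole–Hopf transform. That transform does not in general linearize our phase equation, which is anisotropic and has variable coefficients. Instead we solve the phase equation exactly and correct the phase at discrete times. The corrections are summable, so the scalar maximum principle controls the system.

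Throughout, $\chi$ is a smooth nondecreasing function with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$.

## 2. Proof of Theorem 1

In this section $\|\cdot\|$ is the supremum norm in $x$. We use the standard Gaussian bound $C\tau^{-1}e^{C\tau-|x-y|^2/(C\tau)}$ for the kernel, over elapsed time $\tau$, of $\partial_t-D\Delta$ with a bounded potential.

### 2.1 Convergence in a cone

**Lemma 3.** *There are $\delta,c_0,C>0$ with the following property. Let $N\in\mathbb N\cup\{\infty\}$, let $\varepsilon$ be small, and suppose $\|u-U\|\le\delta$ on $[0,N]$. Then for some $|g|\le C\varepsilon$,*
$$|u-U_g|\le C\varepsilon e^{-c_0t}\qquad\text{for }|x|\le6c_0t,\quad t\le N. \tag{5}$$

*Proof.* Let $\Pi$ be the spectral projection of $\mathcal M$ at $1$. Choose an equivalent norm $\|\cdot\|_h$ on $L^2_h$ in which $\mathcal M(1-\Pi)$ has norm $\rho_0<1$. Note that $L^\infty\subset L^2_h$.

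Put $g_0=0$ and $w_n=u(n)-U_{g_n}(0)$. Choose $g_{n+1}$ so that
$$\partial_gU_g(\cdot,0)|_{g=0}\,(g_{n+1}-g_n)=\Pi w_n,\qquad |g_{n+1}-g_n|\le C\|w_n\|_h.$$
As long as $|g_n|\le\delta$, the difference $u-U_{g_n}$ solves a linear equation with potential $F_u(x,U)+O(\delta)$. Hence
$$w_{n+1}=\mathcal M(1-\Pi)w_n+O(\delta\|w_n\|_h).$$
For small $\delta$, induction gives $\|w_n\|_h+|g_{n+1}-g_n|\le C\varepsilon e^{-cn}$.

Take $g=g_N$, or the limit if $N=\infty$. Then $\|u(t)-U_g(t)\|_h\le C\varepsilon e^{-ct}$. The Gaussian bound gives $|u-U_g|\le C\varepsilon e^{C|x|-ct}$, which implies (5). ∎

Hypothesis (H1) holds uniformly for $U_g$ with $|g|\le1$, on $|x|\ge2$ and with a shifted $S$. In §§2.2–2.4 we write $U,S$ for the shifted objects.

### 2.2 The linear flow far from the core

Let $\mathcal U(t,s)$ be the evolution operator of the linearization at $U$.

**Lemma 4.** *There is $C$ such that for each integer $T\ge1$ there is $R(T)$ with the following property. For $w\in L^\infty$ and $|x|\ge R(T)$,*
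$$|\mathcal U(t,s)w(x)|\le C\|w\|\qquad(0\le s\le t\le T).$$
*Moreover, there is a smooth scalar function $\zeta$ on $|x|\ge R(T)$, with all derivatives bounded, such that*
$$|\mathcal U(T,0)w-U_t(\cdot,0)\zeta|\le CT^{-1/2}\|w\|,\qquad |\nabla^j\zeta|\le CT^{-j/2}\|w\|\quad(0\le j\le4).$$

*Proof.* Let $\mathcal P(t)$ be the linearized evolution at the plane wave $u_\infty(t-k_0x_1)$. Let $p$ span $\ker\mathcal L_0^*$, with $\int_0^1p\cdot u_\infty'=1$. Let $\Gamma_t$ be the Gaussian with Fourier transform $\exp t(-ic_g\xi_1-d_\parallel\xi_1^2-d_\perp\xi_2^2)$. We claim that for $t\ge1$
$$\mathcal P(t)w(x)=u_\infty'(t-k_0x_1)\int\Gamma_t(x-y)\,p(-k_0y_1)\cdot w(y)\,dy+O(t^{-1/2}\|w\|). \tag{6}$$

By the Bloch decomposition, the kernel of $\mathcal P(t)$ is $K^c+K^s$, where
$$K^c=\frac1{4\pi^2}\int\chi_0(\xi)\,e^{i\xi\cdot(x-y)+t\lambda(\xi)}\,w_\xi(t-k_0x_1)\otimes\overline{p_\xi}(-k_0y_1)\,d\xi .$$
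Here $\chi_0$ is a cutoff to a small neighbourhood of $0$, and $w_\xi,p_\xi$ are the smooth normalized eigenfunctions of $\mathcal L_\xi,\mathcal L_\xi^*$ that continue $u_\infty',p$.

Factor out $e^{-ic_g\xi_1t}$ and rescale $\xi$ by $t^{-1/2}$. The amplitude then differs from the one in (6) by $O(t^{-1/2})$ in every Schwartz seminorm, uniformly in the two periodic arguments. So $K^c$ differs from the kernel in (6) by $O(t^{-1/2})$ in $L^1(dy)$.

The operator with kernel $K^s$ has $L^2$ norm at most $Ce^{-ct}$. This follows from (H2) on compact sets of $\xi$, and from an energy estimate for large $\xi_2$. Smoothing over the last unit of time gives $\|K^s(t,x,\cdot)\|_{L^2}\le Ce^{-ct}$. Thus $K^s$ has $L^1$ mass at most $Ct^2e^{-ct}$ on $|x-y|\le t^2$. On the complement, both $K^c$ and the full kernel have mass $O(t^{-1/2})$. This proves (6). In particular $\mathcal P(t)$ is uniformly bounded on $L^\infty$.

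Now fix $T$ and let $|x|\to\infty$. By (H1), the potential $F_u(y,U(y,t))$ approaches that of the plane wave $u_\infty(t-S(x)-k_0\hat x\cdot(y-x))$, locally uniformly in $y-x$. By Duhamel's formula and the Gaussian bound, the two evolutions of $w$ differ at $x$ by $o(1)\|w\|$. Take
$$\zeta(x)=\int_{|y|\ge2}\Gamma_T^{\hat x}(x-y)\,p(-S(y))\cdot w(y)\,dy,$$
where $\Gamma_T^e$ is $\Gamma_T$ rotated to the direction $e$. Derivatives falling on $\hat x$ contribute $o(1)\|w\|$. The other derivatives give the stated bounds. ∎

### 2.3 The phase equation

Give $\nabla^j\phi$ weight $j$, and let weights add under multiplication. For a unit vector $e$, put $\vartheta=t+\phi-k_0e\cdot x$. We seek an approximate solution of the limiting system in the form
$$u_\infty(\vartheta)+W_e(\vartheta;\nabla\phi,\nabla^2\phi),\qquad \phi_t=H_e[\phi].$$
Here $W_e=W^{(1)}+W^{(2)}$ and $H_e=H^{(1)}+H^{(2)}$ are polynomials in the derivatives of $\phi$, of the indicated weights, and $W_e$ is periodic in $\vartheta$.

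The terms of weight $j=1,2$ in the residual are
$$H^{(j)}u_\infty'-\mathcal L_0W^{(j)}+(\text{terms determined at lower weight}).$$
Since $0$ is a simple eigenvalue of $\mathcal L_0$, we can choose $H^{(j)}$ and $W^{(j)}$ to cancel them. We do this for one $e$ and rotate.

Take $\phi=e^{i\xi\cdot x}$ in the terms linear in $\phi$. They produce an eigenpair of $\mathcal L_\xi$ up to an error $O(|\xi|^3)$. Pairing with $p_\xi$ identifies the linear part of $H_e$ with the Taylor polynomial of $\lambda$. Therefore
$$H_e[\phi]=-c_g\partial_e\phi+d_\parallel\partial_e^2\phi+d_\perp\partial_{e^\perp}^2\phi+B_e(\nabla\phi,\nabla\phi) \tag{7}$$
for some quadratic form $B_e$.

Our eikonal equation is (7) with $e=\hat x$, regularized inside the cone where (5) already gives convergence:
$$\phi_t=\tilde\chi H_{\hat x}[\phi]+(1-\tilde\chi)\Delta\phi=:a:\nabla^2\phi+b\cdot\nabla\phi+B(\nabla\phi,\nabla\phi),\qquad \tilde\chi=\chi\Big(\frac{4|x|}{c_0t}\Big). \tag{8}$$
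It is scalar and uniformly parabolic. Its coefficients are functions of $x/t$ with bounded derivatives. Data that are bounded with all derivatives give global smooth solutions [LSU, Ch. V]. Define
$$\mathcal A[\phi]=U(x,t+\phi)+\chi(|x|/2)\,W_{\hat x}(t+\phi-S(x);\nabla\phi,\nabla^2\phi).$$

**Lemma 5.** *Let $\phi$ solve (8) for large $t$, with $P_j:=|\nabla^j\phi|\le1$ for $1\le j\le4$. The residual $\mathcal R=(\partial_t-D\Delta)\mathcal A[\phi]-F(x,\mathcal A[\phi])$ satisfies $|\mathcal R|\le C(P_1+\dots+P_4)$. For $|x|\ge c_0t/2$,*
$$|\mathcal R|\le C\big(|x|^{-\mu}(P_1+P_2)+P_3+P_4+P_1P_2+P_2^2+P_1^3\big).$$

*Proof.* Write $W$ for the second term of $\mathcal A[\phi]$, and evaluate $U$ and its partial derivatives at $(x,t+\phi)$. Since $U$ solves (1),
$$\mathcal R=\phi_tU_t-D\big(2\nabla\phi\cdot\nabla U_t+|\nabla\phi|^2U_{tt}+\Delta\phi\,U_t\big)+(\partial_t-D\Delta)W-\big[F(x,U+W)-F(x,U)\big].$$
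After (8) is used, every term contains a spatial derivative of $\phi$ of order between one and four. This is the first bound.

Now replace $U,F,\nabla S$ by their plane-wave values, and drop $\Delta S$ and all derivatives of $\hat x$. By (H1) this changes $\mathcal R$ by $O(|x|^{-\mu}\sum P_j)$. What remains is the plane-wave residual, which has no terms of weight at most two. ∎

Let $\mathcal S(t,s)$ be the evolution operator of $\psi_t=a:\nabla^2\psi+b\cdot\nabla\psi$.

**Lemma 6.** *Let $1\le s\le t\le2s$ and $0\le T_4\le\dots\le T_1\le s$. For $\psi$ bounded with all its derivatives,*
$$\max_{0\le j\le4}\ \prod_{i\le j}(t-s+T_i)^{1/2}\,\|\nabla^j\mathcal S(t,s)\psi\|\le C\max_{0\le j\le4}\ \prod_{i\le j}T_i^{1/2}\,\|\nabla^j\psi\|.$$

*Proof.* We use Bernstein's method. Write $\psi$ also for the solution, and put $\mathcal K=\partial_t-a:\nabla^2-b\cdot\nabla$. Since $|\nabla^ia|+|\nabla^ib|\le Cs^{-i}$,
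$$\mathcal K|\nabla^j\psi|^2\le-c|\nabla^{j+1}\psi|^2+C\sum_{i=1}^js^{-1-(j-i)}|\nabla^i\psi|^2 .$$
Let $m_j=\delta_1^j\prod_{i\le j}(t-s+T_i)$. Then $m_j'\le j\delta_1m_{j-1}$, and $m_js^{-1-(j-i)}\le C\delta_1m_{i-1}$ for $1\le i\le j$. For small $\delta_1$ we get $\mathcal K\sum_{j\le4}m_j|\nabla^j\psi|^2\le0$. The maximum principle finishes the proof. ∎

### 2.4 Tracking the phase

Assume the hypothesis of Lemma 3 on $[0,N]$. Put
$$\gamma=\mu+\tfrac12\in(1,\tfrac32],\qquad \omega_j(t)=t^{-\min(j/2,\gamma)},\qquad t_n=t_0+nT.$$
We will choose, in this order, a constant $C_1$, a large integer $T$, a large integer $t_0$, and a small $\varepsilon_0$. Constants written $C$ are independent of all four and of $N$.

Set $\phi(t_0)=0$. On each $[t_n,t_{n+1})$ let $\phi$ solve (8). At $t_{n+1}$ it will jump by a smooth function $\psi_{n+1}$. Put $z=u-\mathcal A[\phi]$.

By continuous dependence, there is $K(t_0)\ge1$ such that $\|z(t_0)\|\le\varepsilon_1t_0^{-\gamma}$ with $\varepsilon_1=K(t_0)\varepsilon$. Let $e_n=\varepsilon_1t_n^{-\gamma}$ and $\psi_0=0$. We construct the jumps so that, as long as $t_n\le N$,
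$$\|z(t_n)\|\le e_n,\qquad \|\nabla^j\psi_n\|\le C_1T^{-j/2}e_n\ \ (0\le j\le4),\qquad \phi(t_n)=0\ \text{ on }|x|\le c_0t_n. \tag{9}$$
Suppose (9) holds up to index $n$, and $t_{n+1}\le N$.

**Step 1: derivatives of the phase.** We show that for $t_0\le t<t_{n+1}$
$$\|\nabla^j\phi(t)\|\le CC_1T^{-3/2}\varepsilon_1\omega_j(t)\le\varepsilon_1\omega_j(t),\qquad 0\le j\le4. \tag{10}$$
The second inequality holds once $T$ is large.

The maximum principle gives $\|\phi\|\le\sum_l\|\psi_l\|\le CC_1\varepsilon_1t_0^{1-\gamma}$. This settles $j=0$ for large $t_0$.

Let $X(t)$ be the supremum of $\|\nabla^j\phi(s)\|/\omega_j(s)$ over $t_0\le s\le t$ and $1\le j\le4$. With $s_0=\max(t_0,t/2)$,
$$\phi(t)=\mathcal S(t,s_0)\phi(s_0)+\sum_{s_0<t_l\le t}\mathcal S(t,t_l)\psi_l+\int_{s_0}^t\mathcal S(t,s)B(\nabla\phi,\nabla\phi)\,ds .$$
We estimate $\nabla^j$ of each term by Lemma 6.

* The first term vanishes if $s_0=t_0$. Otherwise, taking all $T_i=0$ bounds it by $CC_1\varepsilon_1t_0^{1-\gamma}t^{-j/2}$.
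* Taking all $T_i=T$ bounds the second term by $CC_1\varepsilon_1t^{-\gamma}\sum_l(t-t_l+T)^{-j/2}$. The last sum is $O(t^{1/2})$ for $j=1$, is $O(\log t)$ for $j=2$, and is $O(T^{-3/2})$ for $j=3,4$.
* Leibniz's rule gives $\|\nabla^iB(\nabla\phi,\nabla\phi)\|\le CX^2s^{-1/2}\omega_{i+1}(s)$ for $0\le i\le3$. Take $T_i=s$ for $i<j$ and $T_i=0$ for $i\ge j$, and use $s^{-1/2}\omega_i\le\omega_{i+1}$. The third term is at most $CX^2\int_{s_0}^t(t-s)^{-1/2}s^{-1/2}\omega_j(s)\,ds\le CX^2\omega_j(t)$.

Since $\gamma>1$, for large $t_0$ we obtain $X\le CC_1T^{-3/2}\varepsilon_1+CX^2$. The function $X$ starts at $0$ and is continuous apart from jumps of size at most $C_1\varepsilon_1$. For small $\varepsilon_1$ this proves (10).

**Step 2: the phase in the cone.** We show that
$$|\nabla^j\phi(x,t_{n+1}^-)|\le CT^{-j/2}e_n\qquad\text{for }|x|\le2c_0t_{n+1},\quad 0\le j\le4. \tag{11}$$

We need two estimates. First, Taylor's formula gives, for $L\ge1$,
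$$(P_1+P_2)(y)\le CL^{-1}\sup_{B(y,L)}|\phi|+CL^2\|\nabla^3\phi\|. \tag{12}$$
Second, regard (8) as a linear equation with the bounded drift $b+B(\nabla\phi,\cdot)$. Put $m(r)=\sup_{|x|\le r}|\phi(x,t_n)|$. Comparison with the supersolution $\exp(C(t-t_n)+\sqrt{1+|x|^2}-r)$ gives
$$|\phi(x,t)|\le m(r)+\varepsilon_1e^{CT+|x|-r},\qquad t_n\le t<t_{n+1}. \tag{13}$$

Let $c_0t_n\le|x|\le5c_0t_n$. By (H1) there is $y\in B(x,2/|k_0|)$ with $|U_t(y,t_n)|\ge c$. At that point, (5) and (9) give $|\mathcal A[\phi]-U|\le2e_n$. Hence at time $t_n$
$$|\phi(x)|\le Ce_n+C\sup_{B(x,2/|k_0|)}(P_1+P_2).$$
Apply (12) with a large fixed $L$, together with (10). Since $\phi(t_n)$ vanishes on $|x|\le c_0t_n$, we get
$$m(r)\le\tfrac12m(r+2L)+Ce_n\qquad(r\le5c_0t_n).$$
Iterating and using $m\le\varepsilon_1$ gives $m(4c_0t_n)\le Ce_n$. By (13), $|\phi|\le Ce_n$ on $\{|x|\le3c_0t_n\}\times[t_n,t_{n+1})$.

Now fix $|x|\le2c_0t_{n+1}$. Remove the constant drift $b(x,t_{n+1})$ by passing to a moving frame, and rescale space by $\sqrt T$ and time by $T$. For large $t_0$ and small $\varepsilon_1$, (8) and (10) bound the coefficients of the linear equation in $C^{5/2,5/4}$ on the unit cylinder, independently of $T$. Interior Schauder estimates give (11).

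**Step 3: the remainder.** On $[t_n,t_{n+1})$ we have
$$\|\mathcal R\|\le CC_1T^{-3/2}e_n.$$
For $|x|\ge c_0t/2$ this follows from Lemma 5 and (10). For $|x|\le c_0t/2$ it follows from the first bound in Lemma 5, from (10), from (12) with $L=1$, and from (13) with $r=c_0t_n$.

The remainder satisfies
$$z_t=D\Delta z+F_u(x,U)z+O\big((\varepsilon_1+|z|)|z|\big)-\mathcal R .$$
Gronwall's inequality gives
$$\|z(t)\|\le C_Te_n\qquad(t_n\le t<t_{n+1}). \tag{14}$$
Apply Duhamel's formula, and Lemma 4 with $w=z(t_n)$. For $|x|\ge c_0t_n$ we get a function $\zeta$ with
$$|\nabla^j\zeta|\le CT^{-j/2}e_n,\qquad |z(t_{n+1}^-)-U_t\zeta|\le\big(CC_1T^{-1/2}+C_T\varepsilon_1\big)e_n. \tag{15}$$

**Step 4: the jump.** Let $\phi^-=\phi(t_{n+1}^-)$, $\phi^+=\phi^-+\zeta$ and $\chi_*=\chi(|x|/(c_0t_{n+1}))$. Define
$$\phi(t_{n+1})=\chi_*\phi^+,\qquad\text{so that}\qquad\psi_{n+1}=\chi_*\zeta-(1-\chi_*)\phi^- .$$
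By (11) and (15), $\|\nabla^j\psi_{n+1}\|\le CT^{-j/2}e_{n+1}$, with $C$ independent of $C_1$. We take $C_1\ge1$ larger than this $C$.

For $|x|\ge c_0t_n$,
$$\mathcal A[\phi^+]-\mathcal A[\phi^-]=U_t\zeta+O\big(\varepsilon_1|\zeta|+|\nabla\zeta|+|\nabla^2\zeta|\big).$$
So $u-\mathcal A[\phi^+]$ obeys the second bound in (15).

Where $0<\chi_*<1$, the function $\phi^+$ and its first two derivatives are $O(e_n)$. Linearizing $\mathcal A$ at $0$ there gives
$$z(t_{n+1})=\chi_*\big(u-\mathcal A[\phi^+]\big)+(1-\chi_*)(u-U)+O(e_n^2+e_n/t_n).$$
Elsewhere the same identity holds without the error term. By (5),
$$\|z(t_{n+1})\|\le\big(CC_1T^{-1/2}+C/t_0+C_T\varepsilon_1\big)e_n\le e_{n+1},$$
for $T$, $t_0$ and $\varepsilon_0$ chosen in that order. This closes the induction (9).

### 2.5 Conclusion

We return to the original meaning of $U$, and now allow constants to depend on $T$ and $t_0$.

For small $\varepsilon$, the bound $\|u-U\|\le\delta$ holds on $[0,t_0]$. If it holds on $[0,t_n]$, then (10), (14) and $|g|\le C\varepsilon$ improve it to $\|u-U\|\le C\varepsilon$, with $C$ independent of $n$. Local existence and continuous dependence then extend the bound $\delta$ to $[0,t_{n+1}]$. This proves (a).

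Now take $N=\infty$. Part (b) is (5), and part (c) follows from (10) and (14).

For (d), the maximum principle shows that $\|\phi-\tilde\phi\|$ does not increase between jumps. Hence
$$\|\phi(t)-\tilde\phi(t)\|\le\sum_{t_l>s}\|\psi_l\|\le C\varepsilon s^{1-\gamma}.$$
Together with (c), this gives (d). ∎

### 2.6 Reducing (H3) to eigenvalues

**Lemma 7.** *Assume (H2) and $c_g>0$. For small $\eta>0$, the evolution $\mathcal P(t)$ decays exponentially in the norm $\|e^{-\eta x_1}w\|_{L^2}$.*

*Proof.* The weight replaces $\xi_1$ by $\xi_1-i\eta$ in $\mathcal L_\xi$. Near $\xi=0$, the critical eigenvalue then has real part at most
$$-c|\xi|^2-c_g\eta+C\eta(|\xi|+\eta)\le-c_g\eta/2.$$
The uniform exponential decay of the remaining part persists for small $\eta$. ∎

**Proposition 8.** *Assume (H1), (H2) and $c_g>0$, and let $h=e^{-\eta|x|}$ with small $\eta>0$. Then $\mathcal M$ has essential spectral radius less than $1$. Thus (H3) holds exactly when the shifts account for all eigenvalues of modulus at least $1$, counted with algebraic multiplicity.*

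*Proof.* Choose an integer $T$ at which the operator norm in Lemma 7 is at most $1/10$. The kernel of $K=h\mathcal M^Th^{-1}$ is bounded by a Gaussian in $x-y$. Tile the plane by large congruent squares $Q$, and let $2Q$ be their concentric doubles. By Schur's test, $K$ is within $1/5$ of $\sum_Q1_{2Q}K1_Q$ in $L^2$ operator norm.

Each summand is compact. For distant $Q$ it has norm at most $1/5$, by the comparison with a plane wave used in Lemma 4. The doubles overlap at most four times, so the sum over distant $Q$ has norm at most $2/5$. Hence $K$ has essential norm at most $3/5$. ∎

## 3. Proof of Theorem 2

Notation is independent of Section 2. We fix $\alpha$. Constants are uniform in small $q$ unless stated otherwise, and $o(1)$ refers to $q\to0$. Put
$$\Phi=\theta+\Theta,\qquad \ell=f'/f\ge0,\qquad G=1-k^2-f^2\ge0,\qquad \sigma=\kappa+\frac1{1+r},\qquad h=e^{q\Theta}.$$
Since $v\to-k$, the weight $h$ is admissible in (H3). It is the Cole–Hopf transform of the radial phase.

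Let $A_0=f_0e^{i\theta}$ be the degree-one vortex of $\Delta A+(1-|A|^2)A=0$. Its increasing profile is unique, $f_0'(0)>0$, and $1-f_0^2\asymp(1+r)^{-2}$ [HH].

### 3.1 The profile

**Lemma 9.** *For small $q>0$:*

1. *$v\le0$ and $\sup|v|/f=o(1)$. Also $A_q\to A_0$ and $\Theta\to0$ in $C^\infty_{\rm loc}(\mathbb R^2)$.*
2. *$q|v|\le\kappa+\frac3{4r}$ for all $r$, and $q|v|\ge0.9\kappa$ for $r\ge1/\kappa$.*
3. *$v^2+|v'|+1-f^2\le C\sigma^{3/2}$ for all $r$, and $\ell+|\ell'|\le C\sigma^{5/2}$ for $r\ge1$.*
4. *For fixed $q$, $|v+k|+|v'|+G+f'=O(1/r)$.*

*Proof.* Equations (3) read
$$\ell'+\ell^2+\ell/r=r^{-2}+v^2-k^2-G,\qquad v'+(1/r+2\ell)v=-qG. \tag{16}$$

*Part 1.* By (3), $v\le0$, the function $rf^2|v|$ increases, and $|v|\le qr/2$. Elliptic estimates give subsequential limits $\tilde fe^{i\theta}$ of $A_q$ that solve the vortex equation, with $\tilde f$ bounded and nondecreasing.

If $\tilde f\equiv0$, then $1-f^2-v^2\ge\frac12$ on $[0,10]$ for small $q$. Sturm comparison with $J_1(r/\sqrt2)$ would then give $f$ a positive zero. So $\tilde f=f_0$. The smooth radial functions $A_q/(x_1+ix_2)$ therefore converge to $f_0/r>0$, and their arguments $\Theta$ converge smoothly to $0$.

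Next, $fv^2\le\Delta(f-1)+1-f^2$. Integrate this against a bump function on $[r,r+1]$, where $r\ge R\ge1$. We get $\min_{[r,r+1]}v^2\le C(1-f(R))$. Since $rf^2|v|$ increases, $v(r)^2\le C(1-f(R))$. Letting $q\to0$ and then $R\to\infty$ proves part 1.

*A bound on $\ell$.* Differentiating (16) gives
$$-\ell''-(2\ell+1/r)\ell'+(2f^2-4v^2+r^{-2})\ell=2r^{-3}+2v^2/r-2q|v|G. \tag{17}$$
Regard the left side as a linear operator applied to $\ell$. Beyond a fixed radius its zeroth-order coefficient is at least $1$, and it maps $r^{-p}$ to at least $\frac12r^{-p}$ for $1\le p\le3$. The maximum principle gives
$$\ell\le Cr^{-3}+4\|v\|_\infty^2/r\qquad(r\ge1).$$
In particular $r\ell\le\frac1{16}$ for $r\ge r_q:=e^{1/(2q)}$.

*Part 2.* The function $Y=q|v|+q^2\ell$ tends to $\kappa$ at infinity. By (16),
$$Y'+Y/r=q^2v^2-\kappa^2-2q|v|\ell+q^2(r^{-2}-\ell^2)\le Y^2-\kappa^2+q^2r^{-2}. \tag{18}$$
Thus $X=rY/q$ satisfies $(\arctan X)'\le q/r$ and $X(1)=O(q)$. It follows that $|v|\le1/r$ on $[1,r_q]$.

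For $r\ge r_q$, the equality in (18) gives $Y'\ge Y^2-\kappa^2-\frac5{4r}Y$. Hence $\tilde Y=Y-\frac3{4r}$ satisfies
$$\tilde Y'\ge\tilde Y^2-\kappa^2+\frac{\tilde Y}{4r}+\frac3{8r^2}.$$
If $\tilde Y$ ever reached $\kappa$, it would increase from then on and could not tend to $\kappa$. So $Y\le\kappa+\frac3{4r}$ there.

Similarly, if $Y^2<\kappa^2-q^2r^{-2}$ at some point, then (18) forces $Y$ to decrease from then on. This is again impossible. So $Y^2\ge\kappa^2-q^2r^{-2}$. These bounds prove part 2, and they show $v+k=O(1/r)$ for fixed $q$.

*Part 3.* For $r\ge r_q$ we have $1/q\le2\log r$. So the bounds above give $|v|\le k+C(1+r)^{-3/4}$ for all $r$. By (4), $k\le\kappa^{3/4}$, and thus $v^2\le C\sigma^{3/2}$.

The maximum principle in (17), with $p=1$ and $p=\frac52$, now gives $\ell\le C\sigma^{3/2}/r$. Substitute $G$ from the first equation of (16) into (17), and use $q|v|\le C\sigma$. This gives $|\ell''|\le C(|\ell'|+\sigma^{5/2})$. The mean value theorem and Gronwall's inequality on unit intervals give $|\ell'|\le C\sigma^{5/2}$. The bounds on $1-f^2$ and $v'$ follow from (16).

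*Part 4.* Integrate the second equation of (16) over $[r-1,r]$. Since $G$ decreases, $G=O(1/r)$. The same equation then gives $v'=O(1/r)$. ∎

### 3.2 Hypotheses (H1) and (H2)

Part 4 gives (H1), with $u_\infty(\vartheta)=\sqrt{1-k^2}\,e^{2\pi i\vartheta}$, $S=-\Phi/2\pi$ and $k_0=k/2\pi$.

Relative perturbations of the plane wave solve a real $2\times2$ system with constant coefficients. Call its symbol $\mathsf m_q(\xi)$. The eigenvalues of $\mathcal L_\xi$ are those of $\mathsf m_q(\xi_1-nk,\xi_2)-2\pi in$, for $n\in\mathbb Z$. The principal part of $\mathsf m_q$ does not depend on $q$, and its coefficients converge to those of
$$\mathsf m_0(\xi)=-\begin{pmatrix}1&-\alpha\\ \alpha&1\end{pmatrix}\begin{pmatrix}|\xi|^2+2&0\\0&|\xi|^2\end{pmatrix}.$$
For $\xi\ne0$ this matrix has negative trace and positive determinant. Its small eigenvalue is $-(1+\alpha^2)|\xi|^2+O(|\xi|^4)$.

For small $q$, gauge invariance gives $\lambda(0)=0$, and reality gives $\lambda(-\xi)=\overline{\lambda(\xi)}$. So $\operatorname{Re}\lambda\le-c|\xi|^2$ on a fixed neighbourhood of $0$. Outside it, stability persists by continuity and ellipticity. This proves (H2).

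### 3.3 The linearized operator

The linearization of (2) at $A_q$ is $\mathcal L=(1+i\alpha)L$, where
$$Lw=\Delta w+\big[(1+iq)(1-f^2)-iqk^2\big]w-2(1+iq)A_q\operatorname{Re}(\bar A_qw).$$
We regard these as operators on $\mathbb R^2$-valued functions, and then complexify. The period map is $e^{\mathcal L}$, and $\mathcal L$ is sectorial on $L^2_h$. By the spectral mapping theorem for analytic semigroups, (H3) follows from the next proposition.

**Proposition 10.** *For small $q>0$, the only spectrum of $\mathcal L$ on $L^2_h$ in $\operatorname{Re}\lambda\ge0$ is an isolated semisimple eigenvalue $0$. Its eigenspace is spanned by $iA_q$, $\partial_1A_q$ and $\partial_2A_q$.*

The rest of the paper proves this.

**Coordinates.** Write $w=A_q(a+i\varphi)$ and $\psi=\varphi-qa$. Put $\rho=rf^2h^2$ and $\Delta_\rho=\Delta+2(\ell+qv)\partial_r$. From
$$Lw/A_q=\big(\Delta+2\ell\partial_r+2i\nabla\Phi\cdot\nabla\big)(a+i\varphi)-2(1+iq)f^2a$$
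we obtain
$$L\binom a\psi=\binom{\Delta_\rho a-4qva_r-2qr^{-2}a_\theta-2f^2a-2\nabla\Phi\cdot\nabla\psi}{\Delta_\rho\psi+2qr^{-2}\psi_\theta+2(1+q^2)\nabla\Phi\cdot\nabla a}. \tag{19}$$
In these coordinates, multiplication by $1+i\alpha$ is a constant matrix $\mathsf N$ with symmetric part $I+O(q)$. We say $w$ is *in mode $n$* if $(a,\psi)$ is $e^{in\theta}$ times a function of $r$. Each mode is invariant.

These coordinates are singular at the origin, so we also use
$$z=\mathsf Tw=e^{i\theta}(z_1+iz_2),\qquad z_1=fha,\qquad z_2=fh\big(\varphi-q\chi(r)a\big).$$
Here $\mathsf T$ is multiplication by a smooth matrix. It is an isomorphism $L^2_h\to L^2$, and $\mathsf T\to I$ in $C^\infty_{\rm loc}$. On $H^1(\mathbb R^2)$ define
$$\mathfrak a(z,y)=-\langle\mathsf TL\mathsf T^{-1}z,y\rangle,\qquad M=\mathsf T(1+i\alpha)^{-1}\mathsf T^{-1},\qquad \mathfrak a_\lambda(z,y)=\mathfrak a(z,y)+\lambda\langle Mz,y\rangle .$$
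Norms and inner products are those of $L^2(\mathbb R^2)$, except in §3.4. The eigenvalue equation is $\mathfrak a_\lambda(z,\cdot)=0$.

The matrix $M$ is bounded and has uniformly positive symmetric part. Put $\omega_\lambda=e^{-i(1-\delta)\arg\lambda}$ for a small fixed $\delta>0$, and $\omega_0=1$. Then
$$\operatorname{Re}\omega_\lambda\big(P+\lambda\langle Mz,z\rangle\big)\ge c\big(P+|\lambda|\|z\|^2\big)\qquad(P\ge0,\ \operatorname{Re}\lambda\ge0). \tag{20}$$

**The exterior form.** From (3),
$$\frac{\Delta(fh)}{fh}=\kappa^2+V,\qquad V=(1+q^2)\frac{\Delta f}f-\frac{q^2}{r^2}.$$
Put $\mathcal D=r^{-2}\partial_\theta+v(\partial_r-\ell-qv)$. By (19), for $r\ge2$ the two components of $\mathsf TL\mathsf T^{-1}z$ are
$$\begin{aligned}&\big(\Delta-\kappa^2-V-2f^2-2qr^{-2}\partial_\theta-4qv(\partial_r-\ell-qv)\big)z_1-2\mathcal Dz_2,\\&\big(\Delta-\kappa^2-V+2qr^{-2}\partial_\theta\big)z_2+2(1+q^2)\mathcal Dz_1.\end{aligned} \tag{21}$$
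Define the energy density $e(z)^2=|\nabla z|^2+|z_1|^2+\sigma^2|z|^2$ and the model form
$$\mathfrak b(z,y)=\int\nabla z_1\cdot\nabla\bar y_1+\nabla z_2\cdot\nabla\bar y_2+2z_1\bar y_1+\kappa^2z\cdot\bar y-r^{-2}\big(q^2z_2+2q\partial_\theta z_2\big)\bar y_2 .$$
If $z$ or $y$ vanishes on $B_2$, then
$$|\mathfrak a(z,y)-\mathfrak b(z,y)|\le C\int\sigma^{1/2}e(z)e(y). \tag{22}$$

Indeed, Lemma 9 gives $|\Delta f/f|\le C\sigma^{5/2}$ and $|\mathcal Dz_2|\le C\sigma^{3/4}e(z)$. The other terms discarded from the first line of (21) are $O(\sigma e(z))$, and they are paired with $y_1$. In $\int\mathcal Dz_1\,\bar y_2$ we integrate by parts and use $|v'|\le C\sigma^{3/2}$. That bounds it by $C\int|z_1|\sigma^{1/2}e(y)$.

Combining (20) and (22) gives
$$\operatorname{Re}\omega_\lambda\mathfrak a_\lambda(z,z)\ge c\big(\|e(z)\|^2+|\lambda|\|z\|^2\big)\qquad(\operatorname{Re}\lambda\ge0) \tag{23}$$
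in each of two cases:

* $z$ vanishes on $B_{1/\kappa}$;
* $z$ is in a mode $n\ne0$ and vanishes on $B_R$, where $R$ is a large constant.

In the first case $\kappa^2|z|^2$ controls $r^{-2}|z|^2$. In the second the angular derivative does.

**Fredholm property.** The first case of (23), a partition of unity and Gårding's inequality on $B_{2/\kappa}$ show that $\omega_\lambda\mathfrak a_\lambda$ is coercive on $H^1$ up to a compact term. So $\mathcal L-\lambda$ is Fredholm of index zero for $\operatorname{Re}\lambda\ge0$, both on the whole space and in each mode. By analytic Fredholm theory, the spectrum there consists of isolated eigenvalues of finite multiplicity. It remains to find them in each mode.

### 3.4 Mode zero

In this subsection norms and inner products are those of $L^2(\rho\,dr)$. Put $\operatorname{div}_\rho j=(\rho j)'/\rho$.

For a generalized eigenfunction in mode $0$, elliptic regularity shows that $W=(a,\psi)$ is a smooth radial function on $\mathbb R^2$, and that $W,W',W''\in L^2(\rho\,dr)$. Put $j=\psi'+2va$ and
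$$L_sW=(F_1,F_2):=\big(\Delta_\rho a-(2f^2-4v^2)a-2vj,\ \operatorname{div}_\rho j\big).$$
Then
$$\langle L_sW,W\rangle=-\int\big(|a'|^2+|j|^2+(2f^2-4v^2)|a|^2\big)\rho\,dr\le0. \tag{24}$$
By (19),
$$(L-L_s)W=\big(-4qva',\ 2q^2va'-2a\operatorname{div}_\rho v\big).$$
Since $\operatorname{div}_\rho v=q(2v^2-G)=O(q\sigma)$,
$$\|(L-L_s)W\|\le Cq\big(\|a'\|+\|\sigma a\|\big). \tag{25}$$
We now bound the right side by $Cq\|L_sW\|$.

**The flux $j$.** We have $\rho'/\rho=1/r+2\ell+2qv$. By Lemma 9,
$$\rho'/\rho\ge-\frac1{2r}-2\kappa\quad\text{for all }r,\qquad \rho'/\rho\le-\kappa\quad\text{for }r\ge4/\kappa.$$
The function $\rho j$ vanishes at $0$. It also vanishes at infinity, because it and its derivative are integrable. Integrating $(\rho j)'=\rho F_2$ from either end gives
$$|\rho^{1/2}j|(r)\le\begin{cases}C\displaystyle\int_0^r(r/\tau)^{1/4}\,|\rho^{1/2}F_2|(\tau)\,d\tau,& r\le4/\kappa,\\[2mm] \displaystyle\int_r^\infty e^{-\kappa(\tau-r)/2}\,|\rho^{1/2}F_2|(\tau)\,d\tau,& r\ge4/\kappa.\end{cases}$$
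Apply Hardy's inequality to the first line and Young's inequality to the second. Using also $|\rho'/\rho|\le C(\kappa+1/r)$, we obtain
$$\|(\kappa+1/r)j\|+\|j'\|\le C\|F_2\|. \tag{26}$$

**The amplitude $a$.** Put $\tilde a=a+vj$. Then
$$-\Delta_\rho a+(2f^2-4v^2)\tilde a=-F_1+(2f^2-4v^2-2)vj,$$
and the last term is $O(\sigma|j|)$. Test this equation with $\tilde a$, writing $a'=\tilde a'-(vj)'$.

We have $2f^2-4v^2\ge f^2$. Also $\rho\asymp r^3$ on $[0,2]$, so a local Poincaré inequality gives $\|\tilde a\|\le C(\|\tilde a'\|+\|f\tilde a\|)$. Therefore
$$\|\tilde a'\|+\|\tilde a\|\le C\big(\|F_1\|+\|(vj)'\|+\|\sigma j\|\big).$$
With (26) and $|v'|\le C\sigma$, this gives $\|a'\|+\|\sigma a\|\le C\|L_sW\|$. So (25) becomes
$$\|(L-L_s)W\|\le Cq\|L_sW\|.$$

**Conclusion for mode zero.** Suppose $\mathsf NLW=\lambda W+(0,c_1)$, where $\operatorname{Re}\lambda\ge0$ and $c_1$ is a constant. The constant $(0,c_1)$ is orthogonal to $L_sW$. So by (24),
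$$0\ge\operatorname{Re}\langle\mathsf NLW,L_sW\rangle\ge(1-Cq)\|L_sW\|^2 .$$
Hence $L_sW=0$, and (24) shows that $a=0$ and $\psi$ is constant.

Taking $c_1=0$ shows that the only eigenfunction is $iA_q$, with $\lambda=0$. Taking $\lambda=0$ and $c_1=1$ rules out a Jordan block.

### 3.5 Modes $|n|\ge2$

Let $Q$ be the second variation of the energy at the vortex,
$$Q(z)=\int|\nabla z|^2-(1-f_0^2)|z|^2+2f_0^2|z_1|^2,$$
on the space $H$ with norm $\|z\|_H^2=\int|\nabla z|^2+|z_1|^2+(1+r)^{-2}|z|^2$. We use the theorem of del Pino, Felmer and Kowalczyk [DFK], which builds on Mironescu [M]:

*$Q\ge0$ on $H$, and $Q(z)=0$ only for $z\in\operatorname{span}(\partial_1A_0,\partial_2A_0)$.*

This kernel lies in modes $\pm1$. Its part in mode $1$ is spanned by $Z$, where
$$(Z_1,Z_2)=(-if_0',\,f_0/r)\,e^{i\theta}.$$

The form $Q$ is $\mathfrak a$ at $q=\kappa=0$, and it satisfies (22) with those values. A partition of unity therefore gives, for $z$ with no mode-zero part and a fixed large $R$,
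$$Q(z)\ge c\|z\|_H^2-C\|z\|^2_{L^2(B_R)}. \tag{27}$$
Consider a sequence of such functions with $\|z\|_H=1$ and $Q(z)\to0$. A subsequence converges in $L^2(B_R)$. Since $Q\ge0$, the values of $Q$ on differences of its terms tend to zero. By (27), the subsequence converges in $H$ to a nonzero element of the kernel.

Next we compare $\mathfrak a$ with $Q$. Their coefficients converge on bounded sets, and (22) applies to both outside a large ball. Hence
$$\mathfrak a(z,z)=Q(z)+\kappa^2\|z\|^2+o(1)\big(\|z\|_H^2+\kappa^2\|z\|^2\big).$$
Suppose $\mathfrak a_\lambda(z,z)=0$ with $\operatorname{Re}\lambda\ge0$, and put $s=(\kappa^2+|\lambda|)^{1/2}$. Then (20) gives
$$Q(z)+s^2\|z\|^2=o(1)\|z\|_H^2. \tag{28}$$
By the compactness just proved, for small $q$ there is no such $z\ne0$ in any mode $|n|\ge2$.

### 3.6 Modes $\pm1$

By conjugation it suffices to treat mode $1$. Perturbation theory alone cannot settle it, because $Z\notin L^2$ and $\kappa$ is exponentially small.

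Translations of $A_q$ give a kernel element in this mode. Since the index is zero, there is $z^*\ne0$ in mode $1$ with $\mathfrak a(\cdot,z^*)=0$.

**Lemma 11.** *For small $q$, every eigenfunction $z$ in mode $1$ with $\operatorname{Re}\lambda\ge0$ satisfies $\langle Mz,z^*\rangle\ne0$.*

The lemma completes the proof of Proposition 10, for three reasons.

* Testing the eigenvalue equation with $z^*$ gives $\lambda\langle Mz,z^*\rangle=0$, so $\lambda=0$.
* A kernel of dimension at least two would contain a nonzero element with zero pairing.
* A Jordan block would give $\mathfrak a(\tilde z,\cdot)=-\langle Mz,\cdot\rangle$, and so again zero pairing.

*Proof of Lemma 11.* Suppose the pairing vanishes along a sequence $q\to0$. By (28), after normalizing and passing to a subsequence,
$$z\to Z,\quad z^*\to Z\quad\text{in }H,\qquad s\|z\|+\kappa\|z^*\|\to0.$$
In particular $s\to0$. Write $z_2=\zeta(r)e^{i\theta}$, and put
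$$\nu=1-iq,\qquad \mathcal C_r=\{r<|x|<2r\},\qquad E(r)^2=\int_{|x|>r}e(z)^2+|\lambda||z|^2 .$$
Fix a large $R$ and let $r_1=1/(Rs)$. We claim that for small $q$, with $C$ independent of $R$,
$$|r^\nu\zeta(r)-1|\le CR^{-1/2}\quad\text{and}\quad E(r)\le C/r\qquad(R\le r\le r_1), \tag{29}$$
$$\sum_{l\ge0}\|z\|_{L^2(\mathcal C_{2^lr_1})}\le CR. \tag{30}$$

**A Caccioppoli inequality.** Let $r\ge R$ and $\eta=\chi(|x|/r)$. Since $\mathfrak a_\lambda(z,\eta^2z)=0$, the quantity $\mathfrak a_\lambda(\eta z,\eta z)$ equals a sum of commutator terms containing $\nabla\eta$. In (21), every term with $v\partial_r$ either acts on the first component or belongs to the first equation. Hence
$$|\mathfrak a_\lambda(\eta z,\eta z)|\le C\|z\nabla\eta\|\big(\|e(\eta z)\|+\|z\nabla\eta\|\big).$$
By (23),
$$E(2r)\le Cr^{-1}\|z\|_{L^2(\mathcal C_r)}. \tag{31}$$
The square of the right side is at most $C(E(r)^2-E(2r)^2)$. So for a fixed $\vartheta<1$,
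$$E(2r)\le\vartheta E(r). \tag{32}$$

**Propagation between scales.** Let $R\le r\le r_1$ and $r\le r'\le2r$. Define
$$\xi_0(\tau)=\begin{cases}0,&\tau\le r,\\ \tau^\nu-r^{2\nu}\tau^{-\nu},&r\le\tau\le r',\\ (r'^{2\nu}-r^{2\nu})\tau^{-\nu},&\tau\ge r'.\end{cases}$$
Then $|\xi_0|+\tau|\xi_0'|\le Cr^2/\tau$. Integration by parts gives
$$\int\big(\zeta'\xi_0'+\nu^2\tau^{-2}\zeta\xi_0\big)\tau\,d\tau=2\nu\big(r'^\nu\zeta(r')-r^\nu\zeta(r)\big). \tag{33}$$

Put $\xi=(1-\chi(s\tau))\xi_0$, and test the eigenvalue equation with $(y_1,y_2)=(0,\bar\xi e^{i\theta})$. This function satisfies
$$\|e(y)\|\le Cr,\qquad s\|y\|\le Csr^2\sqrt{\log(4/(sr))}\le Cr(sr)^{1/2}.$$
Since $1-q^2-2iq=\nu^2$, the quantity $\mathfrak b(z,y)-\kappa^2\langle z,y\rangle$ is $2\pi$ times the integral in (33), with $\xi$ in place of $\xi_0$. There are three errors:

* replacing $\xi$ by $\xi_0$ costs $Csr^2E(r)$;
* the terms in $\kappa^2$ and $\lambda$ cost $Cs\|y\|E(r)$;
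* by (22) and $\sigma(r)\le2/r$, replacing $\mathfrak a$ by $\mathfrak b$ costs $Cr^{1/2}E(r)$.

Therefore
$$|r'^\nu\zeta(r')-r^\nu\zeta(r)|\le C\big(r^{-1/2}+(sr)^{1/2}\big)\,rE(r). \tag{34}$$

**Proof of (29) and (30).** Let $E_*=\sup_{R\le r\le r_1}rE(r)$. On $[R,2R]$, convergence to $Z$ gives $rE(r)\le C$ and $|r^\nu\zeta-1|\le C/R$. Summing (34) over dyadic scales gives
$$|r^\nu\zeta(r)-1|\le CR^{-1/2}(1+E_*)\qquad(R\le r\le r_1).$$
For $R\le r\le r_1/2$, inequality (31) gives
$$2rE(2r)\le C\sup_{[r,2r]}|\tau^\nu\zeta(\tau)|+CE(r)\le C+CR^{-1/2}E_* .$$
For large $R$ it follows that $E_*\le C$, which proves (29). Finally $\|z\|_{L^2(\mathcal C_r)}\le E(r)/s$, so (29) and (32) give (30).

Estimates (22) and (23) hold for the adjoint form as well. So the same argument applies to $z^*$, with $\bar\nu$ in place of $\nu$ and $\kappa$ in place of $s$. Its range $[R,1/(R\kappa)]$ contains $[R,r_1]$. In particular $\|z^*\|_{L^2(\mathcal C_r)}\le CR$ for every $r\ge R$.

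**The pairing.** The region $|x|<R$ contributes $O_R(1)$ to $\langle Mz,z^*\rangle$. By (30), so does the region $|x|>r_1$. In between, the terms containing $z_1$ or $z_1^*$ contribute $O(1/r)$ on each $\mathcal C_r$, by (29), and these contributions are summable.

For $r\ge2$ we have $M=\mathsf N^{-1}$ in the coordinates $(z_1,z_2)$, so $M_{22}=(1+\alpha^2)^{-1}+O(q)$. Hence
$$\langle Mz,z^*\rangle=2\pi M_{22}\int_R^{r_1}r^{-1+2iq}\big(1+O(R^{-1/2})\big)\,dr+O_R(1).$$

Let $\Lambda=\log(r_1/R)$, which tends to infinity. By the wavenumber formula (4),
$$q\Lambda\le q\log(1/\kappa)=\frac\pi2+o(1).$$
So the integrand turns through at most half a circle, up to $o(1)$, and cannot cancel:
$$\Big|\int_R^{r_1}r^{-1+2iq}\,dr\Big|=\frac{\sin(q\Lambda)}q\ge\frac\Lambda2 .$$
Fixing $R$ large, we obtain $|\langle Mz,z^*\rangle|\ge c\Lambda-O_R(1)\to\infty$. This is a contradiction. ∎

This proves Proposition 10, and hence (H3). Theorem 2 now follows from Theorem 1. ∎
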